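\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mm}{\mathfrak m}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Rm}{\mathcal R}
\newcommand{\LL}{\mathsf L}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

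\title{An $\RCD(0,N)$ space which is not a limit of manifolds\\ with non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is a compact non-collapsed $\RCD(0,N)$ space which is not a measured Gromov--Hausdorff limit of closed Riemannian manifolds with non-negative Ricci curvature, even if collapse, weights and unbounded dimensions are allowed.

This follows from a rigidity theorem of Bochner type, in which the flat torus is replaced by a Ricci-flat orbifold of large dimension with singularities modelled on $\R^n/\pm1$.
\end{abstract}

\tableofcontents

\section{Introduction}

The following is a classical consequence of the work of Bochner and of Cheeger--Gromoll \cite{CG}.

\begin{theorem}\label{thm:boch}
Let $M$ be a closed Riemannian manifold with non-negative Ricci curvature which is sufficiently close to a given flat torus $\T^n$ in the Gromov--Hausdorff sense. Then $M$ is isometric to $(\R^n\times F)/\Z^n$ for some closed manifold $F$.
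\end{theorem}

Indeed, closeness to the torus produces $n$ independent classes in the first cohomology group of $M$, and Bochner's formula forces their harmonic representatives to be parallel. The dimension of $M$ plays no role.

Using the calculus of \cite{Gigli14}, Gigli and Rigoni \cite{GR} brought this argument to the $\RCD$ spaces of \cite{AGS,Gigli12}: an $\RCD(0,N)$ space with $N$ independent harmonic $1$-forms is a flat torus. The corresponding stability theorem, due to Colding \cite{Colding} for manifolds, was then obtained in \cite{MMP}. Behind all results of this kind lies the question of how much larger the synthetic class is than the smooth one:
\begin{quote}
is every compact $\RCD(0,N)$ space a limit of closed Riemannian manifolds with non-negative Ricci curvature?
\end{quote}
If the manifolds are not allowed to collapse, the answer is known to be negative. Spaces with boundary are excluded by \cite{CC97}, and the suspension of $\R\mathrm P^2$ by \cite{ST}; see \cite[Remark 1.1]{KM} and the discussion of smoothability in \cite{BPS}. These obstructions disappear under collapse. For instance, the quotient of a closed manifold with $\Ric\ge0$ by a finite group of isometries is always a collapsed limit of such manifolds, and the examples in \cite{Lott,PW,HNW} show how flexible collapsed limits are in general. To the best of our knowledge, no obstruction valid in every dimension was available.

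We denote by $\M$ the class of closed connected Riemannian manifolds, \emph{of arbitrary dimension}, endowed with a smooth probability measure $\mm=e^{-f}\mathrm{vol}$ such that $\Ric+\nabla^2f\geq0$. All reference measures are normalized to have mass one. Our aim is to prove:

\begin{theorem}\label{thm:example}
For every sufficiently large $n$ divisible by $4$ there is a compact non-collapsed $\RCD(0,n)$ space $X$ such that:
\begin{itemize}
\item[i)] $X$ is not a measured Gromov--Hausdorff limit of elements of $\M$;
\item[ii)] as a metric space, $X$ is not a Gromov--Hausdorff limit of closed $N$-manifolds with $\Ric\geq0$, for any $N$;
\item[iii)] $X$ is a measured Gromov--Hausdorff limit of closed $(2n-1)$-manifolds $M_i$ with $\Ric\geq-1/i$.
\end{itemize}
\end{theorem}

The space $X$ is a Calabi--Yau orbifold with exactly one singular point. We deduce Theorem \ref{thm:example} from an extension of Theorem \ref{thm:boch}. Let us call \emph{antipodal orbifold} a compact connected Riemannian orbifold whose singular set is non-empty and consists of points modelled on $\R^n/\pm1$. We write $\Gamma$ for its orbifold fundamental group and $\tilde X$ for its orbifold universal cover. A Ricci-flat orbifold is \emph{integrable} if all its infinitesimal Ricci-flat deformations come from actual ones (Definition \ref{def:int}).

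\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ with the following property. Let $X$ be an integrable Ricci-flat antipodal orbifold of dimension $n\geq n_0$, and let $M\in\M$ be sufficiently close to $X$ in the measured Gromov--Hausdorff sense, depending only on $X$. Then $\tilde X$ is a manifold and $M$ is isomorphic to
\[
(\tilde X\times F)/\Gamma .
\]
Here $\tilde X$ carries the lift of a Ricci-flat metric on $X$, the fibre $F$ belongs to $\M$, the group $\Gamma$ acts on $F$ by measure preserving isometries, and the diagonal action is free.
\end{theorem}

In particular $X$ is never a limit of manifolds with positive Ricci curvature, and we can tell exactly when it is a limit of manifolds with non-negative Ricci curvature:

\begin{corollary}\label{cor:good}
For $X$ as in Theorem \ref{thm:main} the following are equivalent:
\begin{itemize}
\item[a)] $X$ is a measured Gromov--Hausdorff limit of elements of $\M$;
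\item[b)] $X$ is a Gromov--Hausdorff limit of closed manifolds of a fixed dimension with $\Ric\geq0$;
\item[c)] $X$ is the quotient of a closed Riemannian manifold by a finite group of isometries.
\end{itemize}
\end{corollary}

Theorem \ref{thm:main} applies to $\T^n/\pm1$. This space is simply connected, and yet for $n\geq n_0$ every $M\in\M$ close to it has a double cover with first Betti number at least $n$. Some restriction on $n$ is necessary: $\T^2/\pm1$ is a limit of convex surfaces, while for $n=3$ and $n=4$ the space $\T^n/\pm1$ is a limit of Ricci-flat K3 surfaces, by \cite{Foscolo} and by the Kummer construction \cite{LS}.

The proof of Theorem \ref{thm:boch} is of no direct use here, as there may be no cohomology and no lines. Moreover, nothing is known about $M$ near the singular points, and no estimate may depend on its dimension. Our strategy is the following.
\begin{itemize}
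\item[-] We use eigenfunctions to define a map $u:M\to X$. Near a singular point they play the role of the quadratic map $x\mapsto x\otimes x$, and $u$ is their square root. Since $X$ is Ricci-flat, the error terms in Bochner's formula for $u$ are quadratic in the failure of $u$ to be a harmonic Riemannian submersion. However, the square root may branch, and branching contributes with the wrong sign. This is what happens for $n\leq4$.
\item[-] We enclose the branch set in a bad set $\B$ and build a cut-off function which removes the deep part of $\B$, and whose energy is at most $Cn^{-7}$ times the capacity of $\B$. This is the heart of the paper. It combines local hypercontractivity of the heat flow with a Hardy inequality whose constant is of order $n^2$.
\item[-] We bound the capacity of $\B$ by a lower power of $n$ times the Hessian term in Bochner's formula. For $n$ large the cost of the cut-off is then absorbed.
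\item[-] The resulting reverse Poincar\'e inequality and a blow-up argument show that, after adjusting finitely many parameters, $u$ is exactly a totally geodesic Riemannian submersion.
\end{itemize}

Embeddings by eigenfunctions go back to \cite{BeBeGa}, the comparison of $|x|^2$ with a solution of $\Delta b=2n$ to \cite{CC96}, and the use of integrability in a blow-up argument to \cite{AA} (see \cite{CT} for Ricci-flat cones). Among related results, smooth metrics with parallel spinors are rigid under smoothly small perturbations with non-negative scalar curvature \cite{DWW}, and there are obstructions to the non-collapsed desingularization of Einstein orbifolds by Einstein metrics \cite{Biquard,Ozuch,Yao}. The need for a large dimension has an algebraic counterpart: for $k\geq3$ the singularity $\mathbb C^k/\pm1$ has neither smoothings nor crepant resolutions \cite{Schl,Reid}.

We conclude with two things that we do not do. We make no attempt to estimate $n_0$. Also, in view of $(iii)$, Theorem \ref{thm:example} does not decide whether every $\RCD(K,N)$ space is a limit of manifolds with a lower Ricci bound \emph{worse} than $K$. It shows that a loss in the bound cannot be avoided.

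\section{Preliminaries}

Throughout, $C$ denotes an absolute constant and `$n$ large' means larger than an absolute constant. Constants depending on $n$, or on $X$, are written $C(n)$ and $C_X$. Tensors and differentials carry the Hilbert--Schmidt norm, and integrals are taken with respect to $\mm$.

\subsection{Heat flow and capacity}

Let $M\in\M$, let $\Delta$ be its weighted Laplacian and $P_t=e^{t\Delta}$. For $\varphi$ with values in a Euclidean space we have
\begin{gather}
|\nabla P_t\varphi|\leq P_t|\nabla\varphi|,\label{eq:BE}\\
2t|\nabla P_t\varphi|^2\leq P_t|\varphi|^2-|P_t\varphi|^2\leq 2tP_t|\nabla\varphi|^2,\label{eq:poinc}
\end{gather}
and for real valued $\varphi\geq0$
\begin{gather}
\big(P_t(P_{2t}\varphi)^4\big)^{1/4}\leq\big(P_{3t}\varphi^2\big)^{1/2},\label{eq:hyper}\\
\sup P_t\varphi\leq e^{\mathrm{diam}(M)^2/4t}\|\varphi\|_{L^2}.\label{eq:ultra}
\end{gather}
See \cite[Chapters 3--5]{BGL}. The usual proof of \eqref{eq:BE} by the Bochner and Kato inequalities applies to vector valued functions. Inequality \eqref{eq:hyper} is local hypercontractivity \cite{BBG}, and \eqref{eq:ultra} follows by integrating Wang's Harnack inequality \cite{Wang}.

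The \textbf{capacity} $\Capa(\B)$ of a compact set $\B\subset M$ is the infimum of $\int|\nabla w|^2+w^2$ over Lipschitz functions with $w\geq1$ on $\B$. The \textbf{equilibrium potential} of $\B$ is a function $p\in W^{1,2}(M)$ with $0\leq p\leq1$ and $p=1$ a.e.\ on $\B$, such that $\nu:=(1-\Delta)p$ is a non-negative measure and
\[
\int|\nabla p|^2+p^2=\nu(M)=\Capa(\B),
\]
see \cite[Chapter 2]{FOT}. In particular $e^{-t}P_tp$ is non-increasing in $t$ and is a.e.\ bounded by $p$.

\subsection{Bochner's formula for maps}

Let $u$ be a smooth map from an open subset of $M$ to a Ricci-flat manifold. With $\partial_k$ denoting derivatives along an orthonormal frame of $M$, we put
\[
A:=\sum_k\partial_ku\otimes\partial_ku,\qquad D:=A-I,\qquad \tau:=\tr\nabla\d u-\d u(\nabla f).
\]
Thus $D=0$ means that $u$ is a Riemannian submersion. For every function or tensor $\varphi$ on the target,
\begin{equation}\label{eq:chain}
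\Delta(\varphi\circ u)=(\Delta\varphi)\circ u+\nabla^2\varphi(D)+\nabla_\tau\varphi .
\end{equation}
Let $\Rm$ be the action of the curvature of the target on symmetric $2$-tensors, with the sign for which $\Rm(I)$ is the Ricci tensor. It is self-adjoint, and here $\Rm(I)=0$. The Eells--Sampson formula \cite{ES}, in weighted form and before taking the trace, reads
\begin{equation}\label{eq:boch}
\tfrac12\Delta D+\Sym\big(\Rm(D)A\big)=Q+\Sym\sum_k\nabla_k\tau\otimes\partial_ku ,
\end{equation}
where
\[
Q:=\sum_{j,k}\nabla_j\partial_ku\otimes\nabla_j\partial_ku+\sum_{j,k}(\Ric+\nabla^2f)_{jk}\,\partial_ju\otimes\partial_ku .
\]
Notice that $Q\geq0$ and $\tr Q\geq|\nabla\d u|^2$. Let $\chi$ be Lipschitz with compact support in the domain of $u$. We take the trace of \eqref{eq:boch}, multiply by $\chi^2$, integrate by parts and use Young's inequality to get
\begin{equation}\label{eq:intboch}
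\int\chi^2\tr Q\leq4\int\chi^2|\tau|^2+6\int|\nabla\chi|^2|\d u|^2+2\int\chi^2|\langle\Rm(D),D\rangle| .
\end{equation}
We shall also use \eqref{eq:intboch} with Euclidean target, in which case $\tau=\Delta u$ and $\Rm=0$.

\subsection{Ricci-flat orbifolds}

Let $(X,g)$ be a Ricci-flat antipodal orbifold and $X^\circ$ its regular part. A tensor is smooth on $X$ if it is smooth in the orbifold charts. Smooth vector fields vanish at the singular points. Hence there are no non-zero parallel ones, and the rough Laplacian $\Delta$ is invertible on vector fields.

The Lichnerowicz Laplacian $\Delta_L:=\Delta+2\Rm$ on symmetric $2$-tensors is intertwined with $\Delta$ by the trace, the divergence and the symmetrized derivative $\nabla^s$ of vector fields. It follows that the elements of the finite dimensional space $\ker\Delta_L$ have constant trace and zero divergence.

\begin{definition}[Integrability]\label{def:int}
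We say that $X$ is integrable if there is a smooth family of Ricci-flat orbifold metrics $g_a=g+a+O(|a|^2)$, where $a$ ranges in a neighbourhood of $0$ in $\ker\Delta_L$.
\end{definition}

For $\T^n/\pm1$ the kernel consists of the constant tensors, and we can take $g_a=g+a$.

\subsection{Convergence}\label{se:conv}

Let $M_i\in\M$ converge to $X$ in the measured Gromov--Hausdorff sense. Then these are $\RCD(0,\infty)$ spaces of uniformly bounded diameter. We use the notions of convergence of functions from \cite{GMS,AH}, and the following results proved there:
\begin{itemize}
\item[-] sequences bounded in $W^{1,2}$ have subsequences converging strongly in $L^2$;
\item[-] the heat flow preserves strong $L^2$ convergence;
\item[-] the eigenvalues converge and, along a subsequence, orthonormal bases of eigenfunctions converge strongly in $W^{1,2}$ to such a basis on $X$;
\item[-] strong $W^{1,2}$ convergence implies strong $L^1$ convergence of the scalar products of the gradients.
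\end{itemize}
Let $\varphi_i\to\varphi$ be vector valued maps whose components are convergent linear combinations of a fixed number of these eigenfunctions. By \eqref{eq:ultra} and \eqref{eq:poinc}, the $\varphi_i$ and $\Delta\varphi_i$ are equi-Lipschitz, so they converge uniformly. By \eqref{eq:BE},
\begin{equation}\label{eq:subh}
|\nabla\varphi_i|\leq P_t|\nabla\varphi_i|+t\sup|\nabla\Delta\varphi_i| .
\end{equation}
For fixed $t$ the functions $P_t|\nabla\varphi_i|$ are equi-Lipschitz too, and thus converge uniformly to $P_t|\nabla\varphi|$. Since $|\nabla\varphi|$ is continuous on $X$, letting $t\downarrow0$ gives
\begin{equation}\label{eq:usc}
\limsup_i|\nabla\varphi_i|(x_i)\leq|\nabla\varphi|(x)\qquad\text{whenever }x_i\to x .
\end{equation}

\section{Calculus Tools}

In this section we fix $M\in\M$, a large integer $n$, a smooth map $V:M\to\R^L$ and a vector $\beta\in\R^L$ with $|\beta|\leq\sqrt n$. We put
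\[
s:=|V|,\qquad b:=\langle V,\beta\rangle,\qquad G^2:=|\nabla b|^2+\tfrac1n|\nabla V|^2 ,
\]
so that $|\nabla s|\leq\sqrt n\,G$. The model to keep in mind is $V(x)=x\otimes x$ on $\R^n/\pm1$, with $\beta$ the identity matrix. There $s=b=|x|^2$, $\Delta V=2\beta$ and $G^2=(6+\frac2n)s$.

\begin{assumption}\label{ass:A}
$\B$ is a compact set with $\{s=0\}\subset\B\subset\{s\leq1\}$, $p$ is its equilibrium potential, and for all $t\in[0,1]$:
\begin{itemize}
\item[(A1)] $\Delta b\geq n$, $|\Delta V|\leq n$ and $|P_tV-V|\leq nt$ on $\{s\leq4\}$;
\item[(A2)] $G\leq P_tG+t$ on $M$;
\item[(A3)] $G^2\leq16$ on $\B$ and $G^2\leq8(s+s^2)$ on $M\setminus\B$;
\item[(A4)] $P_{1/n^2}\,p\leq1/n$ on $M$.
\end{itemize}
\end{assumption}

This assumption is in force throughout the section. It gives no scale invariant information on $\B$. We also fix $\zeta:=\min\{1,(3-s)^+\}$, which satisfies $|\nabla\zeta|^2\leq32n$.

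\subsection{A Hardy inequality and a gradient estimate}

\begin{lemma}[Hardy inequality]\label{le:hardy}
Let $C_*\geq1$ and $n\geq4C_*^2$. Let $\phi\in W^{1,2}_{\rm loc}(\{s>0\})$ be bounded and vanish a.e.\ outside $\{s\leq3,\ G^2\leq C_*s\}$. Then
\[
n^2\int_{\{s>0\}}\frac{\phi^2}{s}\leq16C_*\int_{\{s>0\}}|\nabla\phi|^2 .
\]
\end{lemma}
\begin{proof}
For $\rho,\kappa>0$ put $\psi_\rho:=\min\{1,(s/\rho-1)^+\}$ and test $\Delta b\geq n$ against $\phi^2\psi_\rho/(s+\kappa)$. Where $\phi\neq0$ we have $|\nabla b|^2\leq C_*s$ and $|\nabla b||\nabla s|\leq C_*\sqrt n\,s$. Hence the term containing $\nabla\psi_\rho$ is at most $2C_*\sqrt n\,\kappa^{-1}\|\phi\|_\infty^2\,\mm(\rho\leq s\leq2\rho)$, which tends to $0$ with $\rho$. For $I_\kappa:=\int_{\{s>0\}}\phi^2/(s+\kappa)$ we obtain
\[
nI_\kappa\leq C_*\sqrt n\,I_\kappa+2\Big(C_*I_\kappa\int_{\{s>0\}}|\nabla\phi|^2\Big)^{1/2}.
\]
Since $C_*\sqrt n\leq n/2$, we conclude by letting $\kappa\downarrow0$.
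\end{proof}

Put $\delta:=10^{-3}$ and $t_*:=1/(100n)$. The next lemma shows that the bound $G^2\leq Cs$ persists at the points of $\B$ from which heat escapes quickly.

\begin{lemma}\label{le:moment}
Let $s(x)\leq2$ and $0<t_0\leq t_*$, and assume that $P_t\mathbf 1_\B(x)\leq\delta$ for all $t\in[t_0,t_*]$. Then
\[
P_tG^2(x)\leq C\big(s(x)+nt_0\big)\qquad\forall t\in[0,t_0].
\]
\end{lemma}
\begin{proof}
For $t\in[t_0,t_*]$ put $N(t):=P_tG^2(x)$ and $\alpha(t):=s(x)+nt\leq3$. By (A1) and \eqref{eq:poinc} we have $P_ts^2(x)\leq\alpha^2+2ntN$. So (A3) gives
\[
P_t(G^2\mathbf 1_{M\setminus\B})(x)\leq8\big(\alpha+\sqrt{2\alpha N}+\alpha^2+2ntN\big)\leq160\alpha+\tfrac12N,
\]
and therefore $N\leq320\alpha+2P_t(G^2\mathbf 1_\B)(x)$.

If $t\geq t_*/3$, the last term is at most $32\leq C\alpha$. If $t<t_*/3$, we use $G\leq P_{2t}G+2t$ and \eqref{eq:hyper} to get
\[
P_t(G^2\mathbf 1_\B)(x)\leq\sqrt\delta\,\big(P_tG^4(x)\big)^{1/2}\leq\sqrt\delta\,\big(2N(3t)+8t^2\big).
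\]
Since $\alpha(3t)\leq3\alpha(t)$, the finite number $S:=\max_{[t_0,t_*]}N/\alpha$ satisfies $S\leq C+12\sqrt\delta\,S$. Thus $S\leq C$. Finally, for $t\leq t_0$, (A2) and Jensen's inequality give $P_tG^2\leq2P_{t_0}G^2+2t_0^2$.
\end{proof}

\subsection{Cut-off functions of small energy}

To cut off all of $\B$ costs at least its capacity. We now show that it is much cheaper to cut off only the part of $\B$ where the gradient estimate may fail.

\begin{proposition}\label{prop:cut}
Let $n$ be large. For every $\varsigma>0$ there is a Lipschitz function $\chi:M\to[0,1]$, equal to $1$ on $\{s\geq1\}$ and supported in $\{s>0\}$, such that:
\begin{itemize}
\item[i)] if $x\in\supp\chi$ and $s(x)\leq1$, then $G^2(x)\leq Cs(x)$, and there is $y\notin\B$ with $|V(y)-V(x)|\leq s(x)/100$;
\item[ii)] $\displaystyle\int|\nabla\chi|^2\leq Cn^{-7}\Capa(\B)+\varsigma$ and $\mm(\chi<1)\leq C\Capa(\B)+\varsigma$.
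\end{itemize}
\end{proposition}
\begin{proof}
Let $\eta\leq1/800$ be a small absolute constant, to be chosen in Steps 1 and 2. On $\{0<s\leq2\}$ we define
\[
\theta(x):=\frac{\eta\,s(x)}n,\qquad q(x):=\frac1{\theta(x)}\int_{\theta(x)}^{2\theta(x)}e^{-t}P_tp(x)\,\d t .
\]
The function $q$ is smooth and $q\leq p$ a.e. By (A4), $q<\delta/8$ on $\{1\leq s\leq2\}$ for $n$ large.

\medskip\noindent\textbf{Step 1: estimates on $\{q<\delta/2\}$.}
Let $q(x)<\delta/2$. By monotonicity, $P_t\mathbf 1_\B(x)\leq P_tp(x)\leq e^tq(x)\leq\delta$ for $t\in[2\theta,t_*]$. Lemma \ref{le:moment} with $t_0=4\theta$ gives
\begin{equation}\label{eq:mom}
P_tG^2(x)\leq C_1s(x)\qquad\forall t\in[0,4\theta(x)],
\end{equation}
with $C_1$ absolute and independent of $\eta$. From \eqref{eq:poinc} and (A1) we then get
\[
P_{2\theta}\big(|V-V(x)|^2\big)(x)\leq(4C_1\eta+4\eta^2)\,s(x)^2 .
\]
As $P_{2\theta}\mathbf 1_\B(x)\leq\frac12$, for $\eta$ small there is $y\notin\B$ with $|V(y)-V(x)|\leq s(x)/100$. So both conclusions of $(i)$ hold at $x$.

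We have $|\nabla P_tp|\leq(2t)^{-1/2}$ by \eqref{eq:poinc}, and the derivative with respect to $\theta$ of the average defining $q$ is at most $2/\theta$ in absolute value. Hence
\begin{equation}\label{eq:gradq}
|\nabla q|\leq(2\theta)^{-1/2}+2\frac{|\nabla s|}s\leq C\sqrt{\frac n{\eta s}}\qquad\text{on }\{q<\delta/2\}.
\end{equation}
From now on Lemma \ref{le:hardy} is used with $C_*:=\max\{C_1,32\}$.

\medskip\noindent\textbf{Step 2: a first bound on the transition region.}
Let $S:=\{0<s\leq1,\ \delta/8<q<\delta/2\}$. We claim that
\begin{equation}\label{eq:shell}
\int_S\frac ns\leq C\Capa(\B).
\end{equation}
The function $\zeta\min\{p,1-p\}$ vanishes a.e.\ on $\B$, has energy at most $Cn\Capa(\B)$, and is at least $\delta/8$ a.e.\ on $S\cap\{p\leq\delta\}$. So Lemma \ref{le:hardy} bounds the contribution of $S\cap\{p\leq\delta\}$ as required.

The rest of $S$ is the union over $j\geq1$ of the sets
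\[
S_j:=S\cap\{p>\delta\}\cap\{2^{-j}<s\leq2^{1-j}\}.
\]
Put $t_j:=4\eta2^{-j}/n$, so that $2\theta\leq t_j\leq4\theta$ on $S_j$. Put also $\zeta_j:=\zeta_0(2^js)$, where $\zeta_0:\R\to[0,1]$ is a fixed smooth function equal to $1$ on $[1,2]$ and supported in $[\frac12,4]$. Viewing $\zeta_j$ as a function of $2^jV$, we get from (A1) that
\[
|\nabla\zeta_j|^2+|\Delta\zeta_j|\leq Cn\,(4^jG^2+2^j).
\]
By \eqref{eq:mom} it follows that
\begin{equation}\label{eq:eta}
\int_0^{t_j}P_t\big(|\nabla\zeta_j|^2+|\Delta\zeta_j|\big)\,\d t\leq C_2\eta\qquad\text{on }S_j,
\end{equation}
with $C_2$ absolute and independent of $\eta$. We now fix $\eta$, requiring also that $C_2\eta\leq\delta/4$.

Let $\nu_j$ be the restriction of $\nu+|\nabla p|^2\mm$ to $\supp\zeta_j$. Then
\[
(1-\Delta)(\zeta_jp)=\zeta_j\nu-\big(2\langle\nabla\zeta_j,\nabla p\rangle+p\Delta\zeta_j\big)\mm\leq\nu_j+\big(|\nabla\zeta_j|^2+|\Delta\zeta_j|\big)\mm .
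\]
On $S_j$ we have $\zeta_jp>\delta$ and $e^{-t_j}P_{t_j}(\zeta_jp)\leq q<\delta/2$. Duhamel's formula and \eqref{eq:eta} therefore give
\[
\frac\delta2\leq\zeta_jp-e^{-t_j}P_{t_j}(\zeta_jp)\leq\int_0^{t_j}P_t\nu_j\,\d t+\frac\delta4\qquad\text{a.e.\ on }S_j .
\]
Integrating over $S_j$ we find $\mm(S_j)\leq4\delta^{-1}t_j\nu_j(M)$, and so $\int_{S_j}n/s\leq C\nu_j(M)$. The supports of the $\zeta_j$ have bounded overlap, hence $\sum_j\nu_j(M)\leq C\Capa(\B)$. This proves \eqref{eq:shell}.

\medskip\noindent\textbf{Step 3: self-improvement.}
Fix open intervals $(\delta/8,\delta/2)=I_0\Supset I_1\Supset\dots\Supset I_7$ and put
\[
\mu_k:=\int_{\{0<s\leq1,\ q\in I_k\}}\frac ns .
\]
Let $\psi$ be a fixed Lipschitz function supported in $I_k$ and equal to $1$ on $I_{k+1}$. By Step 1 we may apply Lemma \ref{le:hardy} to $\psi(q)$, extended by $0$ to $\{s\geq1\}$. Together with \eqref{eq:gradq}, this gives $n\mu_{k+1}\leq C\mu_k$. Thus $\mu_7\leq Cn^{-7}\Capa(\B)$ by \eqref{eq:shell}.

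\medskip\noindent\textbf{Step 4: conclusion.}
Let $\chi_0$ be a fixed Lipschitz function of $q$, with values in $[0,1]$, equal to $1$ on the left of $I_7$ and to $0$ on its right. We extend it by $1$ to $\{s\geq1\}$. By \eqref{eq:gradq},
\[
\int_{\{s>0\}}|\nabla\chi_0|^2\leq C\mu_7 .
\]
Lemma \ref{le:hardy} applied to $\zeta\chi_0$ shows that $\chi_0^2/s$ is integrable on $\{s>0\}$. With $\psi_\rho$ as in the proof of that lemma, we deduce that
\[
\int\chi_0^2|\nabla\psi_\rho|^2\leq Cn\int_{\{0<s\leq2\rho\}}\frac{\chi_0^2}s\to0\qquad\text{as }\rho\downarrow0 .
\]
We take $\chi:=\chi_0\psi_\rho$ with $\rho$ small. Then $(i)$ and the first part of $(ii)$ hold. For the second part, notice that up to a negligible set $\{\chi<1\}\subset\{p\geq\delta/8\}\cup\{0<s<2\rho\}$.
\end{proof}

\subsection{Estimates for the square root}\label{se:root}

Let now $X$ be an $n$-dimensional antipodal orbifold and $\Theta:X\to\R^L$ a smooth injective map. Put $\Sigma:=\Theta(X)$ and $r:=|\Theta|^{1/2}$. The following conditions say that $\Theta$ resembles $x\otimes x$ near one singular point, and that $V$ almost solves the same equation as $\Theta$.

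\begin{assumption}\label{ass:B}
The set $\{r^2\leq5\}$ contains exactly one singular point, at which $\Theta$ vanishes. Moreover:
\begin{itemize}
\item[(B1)] on $\{r^2\leq5\}$, for all vectors $v$ and symmetric $2$-tensors $S$,
\begin{gather*}
r|v|\leq|\d\Theta(v)|\leq3r|v|,\qquad|\nabla^2\Theta(S)|\leq3|S|,\qquad|\nabla^3\Theta|\leq r/n,\\
|\d\langle\Theta,\beta\rangle|^2+\tfrac1n|\d\Theta|^2\leq7r^2;
\end{gather*}
\item[(B2)] the nearest point projection $\Pi$ onto $\Sigma$ is well defined and smooth on the set of $z$ with $0<|z|<4$ and $\dist(z,\Sigma)<|z|/20$;
\item[(B3)] $\dist(V,\Sigma)<s/100$ on $\{1\leq s\leq4\}$, and
\[
\B=\big\{s\leq1\ :\ G^2\geq8s\ \text{ or }\ \dist(V,\Sigma)\geq s/100\big\};
\]
\item[(B4)] where $V$ lies in the set of (B2), put
\[
u:=\Theta^{-1}\circ\Pi\circ V,\qquad W:=V-\Theta\circ u,\qquad E:=\Delta V-(\Delta\Theta)\circ u ;
\]
then $|E|\leq\kappa+|W|$ for some constant $\kappa\in[0,1]$.
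\end{itemize}
\end{assumption}

Let $\chi$ be given by Proposition \ref{prop:cut}. By part $(i)$ of that proposition, (A3) and (B3),
\begin{equation}\label{eq:onsupp}
G^2\leq C_*s\quad\text{and}\quad\dist(V,\Sigma)\leq\tfrac3{100}s\qquad\text{on }\supp\chi\cap\{s\leq3\}.
\end{equation}
In particular $u$ is smooth near this set. With $D$ and $\tau$ the tensors associated with $u$, we put
\[
H:=\int_{\{s\leq3\}}\chi^2|\nabla\d u|^2,\qquad\E:=\kappa^2+\int_{\{2\leq s\leq3\}}|D|^2+|W|^2+|\nabla W|^2 .
\]

\begin{proposition}\label{prop:root}
Under Assumptions \ref{ass:A} and \ref{ass:B}, for $n$ large we have
\begin{gather*}
\int_{\{s\leq2\}}\chi^2\big(|\tau|^2+|D|^2+|W|^2+|\nabla W|^2\big)+\int|\nabla\chi|^2(1+|\d u|^2)\leq\frac CnH+C(n)(\E+\varsigma),\\
\Capa(\B)+\mm(\chi<1)\leq C(n)(H+\E+\varsigma).
\end{gather*}
\end{proposition}
\begin{proof}
\textbf{Step 1: pointwise estimates.}
We work on $\supp\chi\cap\{s\leq3\}$ and write $r$ for $r\circ u$. By \eqref{eq:onsupp}, $r^2$ is comparable to $s$ and $3|W|\leq r^2/10$. The section $\langle W,\d\Theta(\cdot)\rangle$ of $u^*T^*X$ vanishes identically. Differentiating it once and twice, we get for every vector $v$
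\begin{align}
\langle\partial_kW,\d\Theta(v)\rangle&=-\langle W,\nabla^2\Theta(\partial_ku,v)\rangle,\label{eq:orth1}\\
\langle\Delta W,\d\Theta(v)\rangle&=-2\sum_k\langle\partial_kW,\nabla^2\Theta(\partial_ku,v)\rangle-\Big\langle W,\nabla^2\Theta(\tau,v)+\sum_k\nabla^3\Theta(\partial_ku,\partial_ku,v)\Big\rangle.\label{eq:orth2}
\end{align}
The choice $v=\partial_ku$ in \eqref{eq:orth1} gives $|\d u|\leq4|\nabla V|/r$. Hence
\begin{equation}\label{eq:point}
|\d u|^2+|D|\leq Cn,\qquad|\nabla W|^2+|\nabla s|^2\leq Cns,\qquad|\nabla D|^2\leq Cn|\nabla\d u|^2 .
\end{equation}
By \eqref{eq:chain} we have
\begin{equation}\label{eq:W}
\Delta W+\nabla^2\Theta(D)+\d\Theta(\tau)=E .
\end{equation}
We take the scalar product of \eqref{eq:W} with $W$, and then with $\d\Theta(\tau)$, using \eqref{eq:orth2} for $v=\tau$. This yields
\begin{equation}\label{eq:tau}
|\langle W,\Delta W\rangle|\leq|W|\big(\kappa+|W|+3|D|\big),\qquad|\tau|\leq C\,\frac{\kappa+|W|+|D|}{\sqrt s}+C\sqrt n\,\frac{|\nabla W|}s .
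\end{equation}

\medskip\noindent\textbf{Step 2: integral estimates.}
Put $\phi:=\zeta\chi$ and consider the finite quantities
\begin{gather*}
J:=\int|\nabla\chi|^2,\qquad T:=\int\phi^2|\tau|^2,\qquad Y:=\int\phi^2\frac{|D|^2}s,\\
Z_0:=\int\phi^2\frac{|W|^2}{s^3},\qquad Z_1:=\int\phi^2\frac{|\nabla W|^2}{s^2},\qquad Z_2:=\int\phi^2\frac{|\nabla^2W|^2}s .
\end{gather*}
We write $\alpha\lesssim\alpha'$ for $\alpha\leq C\alpha'+C(n)\E$. All the terms containing $\nabla\zeta$ below are bounded by $C(n)\E$.

Lemma \ref{le:hardy} applied to $\kappa\phi$, $\phi|D|$ and $\phi|W|/s$, together with \eqref{eq:point}, gives
\[
\kappa^2\int\frac{\phi^2}s\lesssim J,\qquad n^2Y\lesssim nH+n^2J,\qquad n^2Z_0\lesssim Z_1+nZ_0+J .
\]
Next we integrate $\phi^2s^{-2}\langle W,\Delta W\rangle$ by parts. We use the first bound in \eqref{eq:tau} and the inequality $|W||D|/s^2\leq n|W|^2/s^3+|D|^2/(ns)$ to get
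\[
Z_1\lesssim nZ_0+Y/n+J .
\]
For $n$ large the terms $nZ_0$ can be absorbed, and we obtain $Y+nZ_0+nZ_1\lesssim H/n+nJ$. The second bound in \eqref{eq:tau} gives
\[
T\lesssim Y+Z_0+nZ_1+J .
\]
Finally we apply \eqref{eq:intboch} to the map $W$ with the cut-off $\phi/\sqrt s$, and bound $\Delta W$ by \eqref{eq:W}. This gives $Z_2\lesssim T+Y+Z_0+nZ_1+nJ$. In summary,
\begin{equation}\label{eq:all}
T+Y+nZ_0+nZ_1+Z_2\lesssim H/n+nJ .
\end{equation}

\medskip\noindent\textbf{Step 3: the capacity of $\B$.}
Put $\omega:=|D|+|W|/s+|\nabla W|/\sqrt s$. At a point of $\supp\phi$ where $\omega\leq1/n$ we have $\dist(V,\Sigma)\leq s/n$ and, by the last bound in (B1),
\[
G\leq\sqrt{7(1+|D|)}\,r+(\sqrt n+1)|\nabla W|<\sqrt{8s}.
\]
Such a point is not in $\B$. Therefore the Lipschitz function $w:=1-\chi+n\phi\omega$, which is supported in $\{s\leq3\}$, is at least $1$ on $\B$. By \eqref{eq:point} and \eqref{eq:all},
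\[
\int|\nabla(\phi\omega)|^2\lesssim n^2J+nH+nZ_0+nZ_1+Z_2\lesssim nH+n^2J .
\]
Moreover $n\int w^2\leq\int w^2\Delta b\leq C\int w|\nabla w|$, because $G\leq C$ on $\{s\leq3\}$. Hence
\begin{equation}\label{eq:cap}
\Capa(\B)\leq C\int|\nabla w|^2\lesssim n^3H+n^4J .
\end{equation}
On the other hand $J\leq Cn^{-7}\Capa(\B)+\varsigma$ by Proposition \ref{prop:cut}. For $n$ large we conclude that
\[
J\leq Cn^{-4}H+C(n)(\E+\varsigma).
\]
We insert this in \eqref{eq:all} and \eqref{eq:cap}. Recalling \eqref{eq:point} and the bound on $\mm(\chi<1)$ in Proposition \ref{prop:cut}, we get both claims.
\end{proof}

\section{Proof of the Main Results}

\subsection{Setting}\label{se:setting}

Let $(X,g)$ be an integrable Ricci-flat antipodal orbifold of large dimension $n$, and let $M_i\in\M$ converge to $X$. To prove Theorem \ref{thm:main} it is enough to show that its conclusion holds for infinitely many $i$. We shall thus pass to subsequences freely.

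\medskip\noindent\textbf{The embedding.}
Let $\mathcal V$ be the span of the eigenfunctions of $-\Delta$ on $X$ with eigenvalue less than $\Lambda$, where $\Lambda$ is not an eigenvalue. A basis of $\mathcal V$ defines a map $\Phi:X\to\R^L$ such that $\Delta\Phi=\LL_0\Phi$ for some matrix $\LL_0$. We can choose $\Lambda$ and the basis so that:
\begin{itemize}
\item[a)] $\Phi$ is injective, and is an immersion on $X^\circ$;
\item[b)] in normal coordinates at each singular point $o$ we have $\Phi(x)=\Phi(o)+\iota_o(x\otimes x)+O(|x|^4)$, with $\iota_o$ a linear isometric embedding of the symmetric matrices in $\R^L$;
\item[c)] at almost every point the linear map $(v,S)\mapsto\d\Phi(v)+\nabla^2\Phi(S)$ is injective.
\end{itemize}
Indeed, finite sums of eigenfunctions are dense in $C^2(X)$. So for $\Lambda$ large we can prescribe the Hessians of an element of $\mathcal V$ at all singular points simultaneously. The maps $\iota_o$ are then injective with independent images, and $(b)$ holds in a suitable basis. Property $(b)$ implies $(a)$ near the singular points, and $(a)$ follows everywhere by compactness after enlarging $\Lambda$. In the same way we obtain $(c)$ at one regular point. It then holds almost everywhere, since $g$ and $\Phi$ are real analytic on $X^\circ$ \cite{DK}.

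Let $g_a$ be as in Definition \ref{def:int}. For $a$ small, the spectral projection of $\Phi$ for the metric $g_a$ gives maps $\Phi_a$ and matrices $\LL_a$, smooth in $a$, with $\Delta_{g_a}\Phi_a=\LL_a\Phi_a$.

\medskip\noindent\textbf{Rescaling.}
We replace $g_a,\Phi_a,\LL_a$ by $\lambda^2g_a,\lambda^2\Phi_a,\lambda^{-2}\LL_a$, and rescale the $M_i$ and the parameter $a$ accordingly. Properties $(a)$--$(c)$ are preserved. For a singular point $o$ put
\[
\Theta:=\Phi_a-\Phi_a(o),\qquad\beta:=\iota_o(I).
\]
For $a=0$ and $\lambda\to\infty$, the metric converges to the Euclidean one and the even map $\Theta$ converges to $\iota_o(x\otimes x)$, smoothly on compact subsets of the chart. We fix $\lambda$ so large that the sets $\{|\Theta|\leq5\}$ of the various singular points are disjoint and, for $a=0$,
\begin{equation}\label{eq:scaled}
\begin{gathered}
|\LL_0\Phi-2\beta|\leq1\ \text{ on }\{|\Theta|\leq5\},\qquad|\LL_0|+|\Rm|+(\sqrt n+1)|\LL_0||\d\Phi|\leq\tfrac12\ \text{ on }X,\\
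|\d\langle\Theta,\beta\rangle|^2+\tfrac1n|\d\Theta|^2\leq7\big(|\Theta|+|\Theta|^2\big)\ \text{ on }X .
\end{gathered}
\end{equation}
For the last bound, notice that before rescaling the left hand side is at most $7|\Theta|+C_X|\Theta|^2$, and that rescaling divides $C_X$ by $\lambda^2$.

We can also assume that (B1) and (B2) hold for all small $a$. Indeed, $x\otimes x$ satisfies (B1) with strict inequalities away from the origin. On $\{z\ne0:\dist(z,\Sigma)\leq|z|/10\}$ its nearest point problem has a unique and non-degenerate solution, given by the top eigenvector. These properties pass to $\Theta$, because $\nabla^3\Theta$ vanishes at $o$ and the dilations $\rho^{-2}\Theta(\rho x)$, $0<\rho\leq1$, are uniformly close to the model.

\medskip\noindent\textbf{Choice of the parameters.}
By Section \ref{se:conv} there are maps $U_i^0:M_i\to\R^L$, converging to $\Phi$ uniformly and in $W^{1,2}$, such that $\Delta U_i^0=\LL_i^0U_i^0$ and $\LL^0_i\to\LL_0$. For $a\in\ker\Delta_L$ and a matrix $B$, both small, we put
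\[
U:=(1+B)U_i^0,\qquad\LL:=(1+B)\LL_i^0(1+B)^{-1},\qquad e_i(a,B):=|\LL-\LL_a|+\big\|\dist(U,\Phi_a(X))\big\|_{L^2}.
\]
Let $\eta_i:=e_i(0,0)^{1/2}+1/i$, which tends to $0$. Let $(a_i,B_i)$ minimize $e_i+\eta_i(|a|+|B|)$ in a fixed small closed ball. Then $|a_i|+|B_i|\leq\eta_i$, and for all $(a',B')$ in the ball
\begin{equation}\label{eq:min}
e_i(a_i,B_i)\leq e_i(a',B')+\eta_i\big(|a'-a_i|+|B'-B_i|\big).
\end{equation}
From now on we use these parameters and mostly omit the index $i$. We choose a Borel map $u:M\to X$ such that $\Phi_a\circ u$ is a point of $\Phi_a(X)$ nearest to $U$, and put $W:=U-\Phi_a\circ u$. Then $\sup|W|\to0$, and the maps $u$ realize the measured Gromov--Hausdorff convergence. The tensors $D,\tau,Q$ are computed with the metric $g_a$. Where $u$ is smooth, \eqref{eq:chain} gives
\begin{equation}\label{eq:Wglob}
\Delta W+\nabla^2\Phi_a(D)+\d\Phi_a(\tau)=\LL_aW+(\LL-\LL_a)U .
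\end{equation}

\subsection{A reverse Poincar\'e inequality}

\begin{lemma}\label{le:check}
Let $o$ be a singular point, $V:=U-\Phi_a(o)$ and $\kappa:=|\LL-\LL_a|\sup|U|$, and define $\B$ as in (B3). Then Assumptions \ref{ass:A} and \ref{ass:B} hold for $i$ large.
\end{lemma}
\begin{proof}
We have $\Delta V=\LL U$ and $P_tV-V=(e^{t\LL}-1)U$. By \eqref{eq:scaled} and uniform convergence, $|\LL U-2\beta|\leq2$ on $\{s\leq4\}$. Since $|\beta|=\sqrt n$, this gives (A1). Property (A2) follows from \eqref{eq:subh} for the map $(b,V/\sqrt n)$, together with \eqref{eq:usc} and \eqref{eq:scaled}.

By \eqref{eq:usc}, \eqref{eq:scaled} and (B1) we have $G^2\leq7(s+s^2)+o(1)$ on $M$ and $G^2\leq7s+o(1)$ on $\{s\leq1\}$. In view of the definition of $\B$, this gives (A3). Since $\sup|W|\to0$, we also get (B3) and $\B\subset\{s\leq o(1)\}$. Testing with $1-\psi_\rho$ we obtain $\limsup_i\Capa(\B)\leq C_X\rho^{n/2-1}$ for every small $\rho>0$. Thus $\Capa(\B)\to0$, and (A4) follows from \eqref{eq:ultra}.

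Finally, $E$ is the right hand side of \eqref{eq:Wglob}, which gives (B4).
\end{proof}

Let $M'$ be the set where $|U-\Phi_a(o)|\geq2$ for all singular points $o$. For $i$ large, $u$ is smooth near $M'$. We define the \textbf{defect} $\eps=\eps_i\geq0$ by
\[
\eps^2:=|\LL-\LL_a|^2+\int_{M'}|D|^2+|W|^2+|\nabla W|^2 .
\]
On $M'$ the integrand is a continuous function of $a$, of $U$ and of the scalar products of the gradients of the components of $U$. These quantities are bounded and converge strongly, and the integrand vanishes on $X$. Hence $\eps_i\to0$.

\begin{proposition}\label{prop:rev}
For $i$ large and every $\varsigma>0$ there is a Lipschitz function $\chi:M\to[0,1]$, equal to $1$ on $M'$, such that $u$ is a smooth map into $X^\circ$ near $\supp\chi$, $|\d u|+|\nabla W|\leq C_X$ on $\supp\chi$, and
\[
\int\chi^2\big(\tr Q+|\tau|^2+|D|^2+|W|^2+|\nabla W|^2\big)+\int|\nabla\chi|^2+\mm(\chi<1)+\sum_o\Capa(\B_o)\leq C_X(\eps^2+\varsigma).
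\]
Here $\B_o$ is the set $\B$ associated with the singular point $o$.
\end{proposition}
\begin{proof}
Let $\chi$ be the product of the functions given by Proposition \ref{prop:cut} at the various singular points. Away from these points $\Phi_a$ is a uniform immersion, and $\sup|W|\to0$. So the proof of \eqref{eq:tau} gives
\[
|\tau|\leq C_X\big(\kappa+|W|+|D|+|\nabla W|\big)\qquad\text{on }M' .
\]
On $M\setminus M'$ we use Proposition \ref{prop:root}, noticing that $\E\leq C_X\eps^2$ and that the sets $\{s\leq3\}$ are disjoint. Since $|\Rm|\leq1$, inequality \eqref{eq:intboch} yields
\[
\int\chi^2\tr Q\leq\frac Cn\int\chi^2|\nabla\d u|^2+C_X(\eps^2+\varsigma),
\]
with $C$ absolute. For $n$ large the first term on the right is absorbed. This is the last condition on $n$, and it fixes $n_0$. The other bounds now follow from Proposition \ref{prop:root} and \eqref{eq:point}.
\end{proof}

\subsection{Vanishing of the defect}

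\begin{proposition}\label{prop:zero}
We have $\eps_i=0$ for all large $i$.
\end{proposition}
\begin{proof}
Assume that $\eps=\eps_i>0$ along a subsequence, and apply Proposition \ref{prop:rev} with $\varsigma=\eps^2$.

\medskip\noindent\textbf{Step 1: blow-up.}
Recall that $u_*\mm$ converges weakly to the measure of $X$. By the Riesz representation theorem, along a subsequence there are a symmetric $2$-tensor $h$ and a vector field $\bar\tau$, both in $L^2(X)$, such that
\[
\frac1\eps\int_M\chi^2\sigma(D)\to\int_X\sigma(h),\qquad\frac1\eps\int_M\chi^2\vartheta(\tau)\to\int_X\vartheta(\bar\tau)
\]
for all smooth symmetric $2$-tensors $\sigma$ and $1$-forms $\vartheta$ on $X$. The functions $\chi^2\sigma(D)/\eps$ and $\chi^2W/\eps$ are bounded in $W^{1,2}$. So the former converge strongly in $L^2$ to $\sigma(h)$, and we may assume that the latter converge strongly to some $\bar W$. Since
\[
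\|(1-\chi^2)W\|_{L^2}\leq\sup|W|\ \mm(\chi<1)^{1/2}=o(\eps),
\]
also $W/\eps\to\bar W$ strongly. We may assume as well that $(\LL-\LL_a)/\eps\to\bar\LL$.

\medskip\noindent\textbf{Step 2: the linearized equations.}
Let $\varphi$ be smooth on $X$. We multiply \eqref{eq:Wglob} by $\chi^2\,\varphi\circ u$, integrate by parts twice and use \eqref{eq:chain}. By Proposition \ref{prop:rev}, the terms containing $\nabla\chi$ and the products of $W$ with $D$ or $\tau$ contribute $O(\eps^2)$. Dividing by $\eps$ and passing to the limit, we get
\begin{equation}\label{eq:lin1}
(\Delta-\LL_0)\bar W=\bar\LL\Phi-\nabla^2\Phi(h)-\d\Phi(\bar\tau)
\end{equation}
in the sense of distributions on the orbifold $X$.

We treat \eqref{eq:boch} in the same way, testing it with $\chi^2\,\sigma\circ u$. Since $Q\geq0$, its contribution is bounded by $C_X\sup|\sigma|\int\chi^2\tr Q=O(\eps^2)$. The curvature term is $\Rm(D)+O(|D|^2)$. For the last term,
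\[
\int\chi^2\sum_k\sigma(\nabla_k\tau,\partial_ku)=-\int\chi^2(\operatorname{div}\sigma)(\tau)+O(\eps^2),
\]
as the errors are controlled by the integrals of $\chi^2|\tau|^2$, $\chi^2|\tau||D|$ and $\chi|\tau||\nabla\chi|$. We obtain
\begin{equation}\label{eq:lin2}
\Delta_Lh=2\nabla^s\bar\tau .
\end{equation}

\medskip\noindent\textbf{Step 3: the limit comes from a change of parameters.}
Let $\xi$ be the vector field of class $W^{2,2}$ with $\Delta\xi=\bar\tau$. By \eqref{eq:lin2} and elliptic regularity, $h_0:=h-2\nabla^s\xi$ belongs to $\ker\Delta_L$. Since $X$ is Ricci-flat,
\[
(\Delta-\LL_0)\big(\d\Phi(\xi)\big)=\nabla^2\Phi(h-h_0)+\d\Phi(\bar\tau).
\]
Let $\dot\Phi$ and $\dot\LL$ be the derivatives of $\Phi_a$ and $\LL_a$ at $a=0$ in the direction $-h_0$. As $h_0$ has constant trace and zero divergence, differentiating $\Delta_{g_a}\Phi_a=\LL_a\Phi_a$ gives
\[
(\Delta-\LL_0)\dot\Phi=\dot\LL\Phi-\nabla^2\Phi(h_0).
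\]
Combining these identities with \eqref{eq:lin1}, we see that $\Psi:=\bar W+\d\Phi(\xi)-\dot\Phi$ solves
\[
(\Delta-\LL_0)\Psi=(\bar\LL-\dot\LL)\Phi .
\]
The spectrum of $\LL_0$ is disjoint from that of $\Delta$ on $\mathcal V^\perp$, so the components of $\Psi$ belong to $\mathcal V$. Thus there is a matrix $B_0$ such that
\begin{equation}\label{eq:B0}
\bar W=B_0\Phi+\dot\Phi-\d\Phi(\xi),\qquad\bar\LL=\dot\LL+B_0\LL_0-\LL_0B_0 .
\end{equation}

\medskip\noindent\textbf{Step 4: use of minimality.}
Define new parameters by $a':=a-\eps h_0$ and $1+B':=(1-\eps B_0)(1+B)$, and let $U'$ and $\LL'$ be the corresponding map and matrix. By the second identity in \eqref{eq:B0} we have $\LL'-\LL_{a'}=o(\eps)$.

Given a smooth vector field $\xi'$ on $X$, let $u'$ be the composition of $u$ with the flow of $\xi'$ at time $-\eps$. Then, uniformly on $M$,
\[
U'-\Phi_{a'}\circ u'=W-\eps\big(B_0\Phi+\dot\Phi-\d\Phi(\xi')\big)\circ u+o(\eps).
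\]
The strong convergence of $W/\eps$ and \eqref{eq:B0} give $\limsup_ie_i(a',B')/\eps\leq\|\d\Phi(\xi-\xi')\|_{L^2}$. Since $\xi'$ is arbitrary, $e_i(a',B')=o(\eps)$. By \eqref{eq:min} it follows that $e_i(a,B)=o(\eps)$, that is, $\bar W=0$ and $\bar\LL=0$.

\medskip\noindent\textbf{Step 5: contradiction.}
Now \eqref{eq:lin1} reads $\nabla^2\Phi(h)+\d\Phi(\bar\tau)=0$, so $h=0$ by property $(c)$. We apply the strong convergence of Step 1 to finitely many $\sigma$ spanning the symmetric tensors away from the singular points, and get $\int_{M'}|D|^2=o(\eps^2)$. Moreover $\|\chi\Delta W\|_{L^2}=O(\eps)$ by \eqref{eq:Wglob}, and hence
\[
\int\chi^2|\nabla W|^2\leq\|W\|_{L^2}\|\chi\Delta W\|_{L^2}+2\sup|W|\,\|\nabla\chi\|_{L^2}\|\chi\nabla W\|_{L^2}=o(\eps^2).
\]
All the terms in the definition of $\eps^2$ are therefore $o(\eps^2)$, which is absurd.
\end{proof}

\subsection{Further properties of $u$ and conclusion}

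\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $i$ large, so that $\eps=0$, and let $\varsigma\downarrow0$ in Proposition \ref{prop:rev}. Since $|W|$ is continuous, we find that $W=0$. So $u=\Phi_a^{-1}\circ U$ is continuous on $M$ and smooth on $M^\circ:=u^{-1}(X^\circ)$. We also find that
\[
D=0,\quad\tau=0,\quad\nabla\d u=0\quad\text{on }M^\circ,\qquad\qquad\Capa(M\setminus M^\circ)=0 .
\]
Thus $u:M^\circ\to(X^\circ,g_a)$ is a proper Riemannian submersion whose vertical and horizontal distributions are parallel, and $\d u(\nabla f)=0$. By the local de Rham theorem it is a flat bundle, locally isometric to a product, and its holonomy acts on the fibre $F$ by isometries preserving $f$. Since $\pi_1(X^\circ)=\Gamma$, we get
\[
M^\circ=(\tilde X^\circ\times F)/\Gamma,
\]
where $\tilde X^\circ$ is the preimage of $X^\circ$ in $\tilde X$. The fibres of $u$ have diameter $o(1)$ in $M$, and the bundle is a product over a ball of fixed radius. Hence $F$ is connected, and so $F\in\M$. A closed set of zero capacity has Hausdorff codimension at least two, and removing it does not change the length distance. Passing to completions we obtain $M=(\tilde X\times F)/\Gamma$.

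It remains to prove that the holonomy along the non-trivial loop around a singular point has no fixed point in $F$. This implies both that the local groups inject in $\Gamma$, so that $\tilde X$ is a manifold, and that the diagonal action is free. In the orbifold chart, for every small $\rho$ we can choose $x$ and $y$ at distance $\rho$ from the origin, with $x$ equidistant from $y$ and $-y$. The geodesics from $x$ to $\pm y$ have length less than $2\rho$ and avoid the origin. They project to two distinct geodesics in $X^\circ$ with the same endpoints, which together form the loop in question. If the holonomy had a fixed point, they would lift horizontally to two distinct geodesics of $M$ with the same endpoints and length less than $2\rho$. For $\rho$ small this is impossible, since $M$ has positive injectivity radius.
\end{proof}

To pass from measured to purely metric convergence we need one more fact.

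\begin{lemma}\label{le:measure}
Let $X$ be a Ricci-flat antipodal orbifold and $\mu$ a probability measure with full support which makes it an $\RCD(0,N)$ space, $N<\infty$. Then $\mu$ is the normalized volume.
\end{lemma}
\begin{proof}
We use the Brunn--Minkowski inequality \cite{Sturm}, which in particular rules out atoms. Let $x,y\in X^\circ$ be close, and extend the segment from $x$ to $y$ up to a point $z$ at a small fixed distance $\ell$ from $x$. The geodesic contraction towards $z$ with ratio $t=1-d(x,y)/\ell$ maps $B_\rho(x)$ into $B_\rho(y)$ for small $\rho$. Hence $\mu(B_\rho(y))\geq t^N\mu(B_\rho(x))$. It follows that $\mu$ has a positive and locally Lipschitz density $\varrho$ on $X^\circ$.

Let $\gamma$ be a unit speed geodesic in $X^\circ$. As $\rho\downarrow0$, the ratio between the volume of the set of midpoints of $B_\rho(\gamma_{-t})$ and $B_\rho(\gamma_t)$ and the volume of a Euclidean $\rho$-ball tends to $1+\frac{t^2}2\Ric(\dot\gamma,\dot\gamma)+O(t^3)=1+O(t^3)$. So the Brunn--Minkowski inequality gives
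\[
2\log\varrho(\gamma_0)\geq\log\varrho(\gamma_{-t})+\log\varrho(\gamma_t)-O(t^3),
\]
and $\log\varrho$ is concave along $\gamma$. Almost every geodesic avoids the singular points for all times and is recurrent in both directions. Hence $\varrho$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:good}]
$(a)\Rightarrow(c)$. Theorem \ref{thm:main} gives a homomorphism from $\Gamma$ to the compact Lie group $\mathrm{Isom}(F)$ which is injective on each local group. Its image is a finitely generated linear group, hence residually finite by Malcev's theorem. So the finitely many local groups inject in a finite quotient of $\Gamma$, and the corresponding cover of $X$ is a closed manifold.

$(c)\Rightarrow(b)$. If $X=X'/\Gamma'$ with $\Gamma'$ finite, we embed $\Gamma'$ in some $SU(k)$. The manifolds $(X'\times SU(k))/\Gamma'$ have $\Ric\geq0$, and they converge to $X$ as the bi-invariant metric of $SU(k)$ shrinks.

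$(b)\Rightarrow(a)$. Along a subsequence the normalized volumes converge to a measure to which Lemma \ref{le:measure} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $X$ be the orbifold of Proposition \ref{prop:CY} below, with $n\geq n_0$. It is a non-collapsed $\RCD(0,n)$ space by \cite{GKMS}. Since $\Gamma$ is trivial and $X$ is singular, $X$ is not a quotient of a manifold. So $(i)$ and $(ii)$ follow from Corollary \ref{cor:good}.

For $(iii)$, notice that $\pm1$ acts freely on $S^{n-1}$. Hence the unit tangent bundle of $X$ is a closed manifold of dimension $2n-1$. We endow it with the connection metric whose fibres are round spheres of radius $\rho$. By O'Neill's formulas \cite[9.70]{Besse} its Ricci curvature is at least $-o(1)$ as $\rho\downarrow0$, and it converges to $X$.
\end{proof}

\appendix
\section{Notes on a Calabi--Yau orbifold}

The construction below is standard. Hodge theory and elliptic estimates hold on compact orbifolds as they do on manifolds \cite{Baily}.

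\begin{proposition}\label{prop:CY}
For every even $k\geq4$ there is an integrable Ricci-flat antipodal orbifold of dimension $n=2k$, with exactly one singular point and with simply connected regular part.
\end{proposition}
\begin{proof}
\textbf{The orbifold.}
Give weight $1$ to the variables $z_0,\dots,z_k$ and weight $2$ to $y$, and put
\[
X:=\big\{z_0\,y^{k/2+1}+z_0^{k+3}+\dots+z_k^{k+3}=0\big\}\subset\mathbb P(1,\dots,1,2).
\]
The polynomial has no critical point other than the origin. The only singular point of $X$ is therefore $[0:\dots:0:1]$. Near it $z_1,\dots,z_k$ are orbifold coordinates, on which the local group acts by $\pm1$. The degree $k+3$ is the sum of the weights, so the canonical bundle is trivial. By the orbifold version of Yau's theorem \cite[Section 6.5]{Joyce}, $X$ has a Ricci-flat K\"ahler metric $g$.

\medskip\noindent\textbf{Topology.}
The link of the affine cone over $X$ is a $(k-1)$-connected manifold of dimension $2k+1$ \cite[Theorem 5.2]{Milnor}. The regular part $X^\circ$ is the quotient, by a free circle action, of the complement of one circle in this link. Hence it is simply connected. The rational Gysin sequence also gives $b_2(X)=1$.

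\medskip\noindent\textbf{Integrability.}
We follow Koiso \cite{Koiso}, see also \cite[Chapter 12]{Besse}. The operator $\Delta_L$ preserves the Hermitian and the skew-Hermitian tensors. By local Weitzenb\"ock identities, the Hermitian part of its kernel is the space of real harmonic $(1,1)$-forms, and the skew-Hermitian part injects in $H^1(X,TX)$. Thus
\begin{equation}\label{eq:dim}
\dim\ker\Delta_L\leq1+\dim_\R H^1(X,TX).
\end{equation}
By \cite{Steenbrink}, $H^1(X,TX)\cong H^{k-1,1}(X)$ is the part of degree $k+3$ of the Jacobian ring. So every infinitesimal deformation of the complex structure $\mathsf J$ is realized by varying the equation of $X$. The implicit function theorem for the Monge--Amp\`ere equation then gives a smooth family of Ricci-flat K\"ahler metrics through $g$, parametrized by the volume and by a ball in $H^1(X,TX)$.

A first variation of the metric in this family is the sum of an element of $\ker\Delta_L$ and of a Lie derivative. Suppose that the first summand vanishes. Then the volume is stationary and, after subtracting the Lie derivative, the variation of $\mathsf J$ is parallel and skew-symmetric. It thus defines a parallel form of type $(2,0)+(0,2)$, which vanishes because $b_2(X)=1$. So the variation of the parameters is zero. By \eqref{eq:dim}, the tangent space of the family is mapped isomorphically onto $\ker\Delta_L$. Composing with diffeomorphisms to remove the Lie derivatives, and changing the parameters linearly, we obtain the family required in Definition \ref{def:int}.
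\end{proof}

\end{document}
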